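\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amssymb,amsthm}
\usepackage{amsmath}
\usepackage{hyperref}

\newcommand{\X}{\mathbf{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\lra}[1]{\left\langle #1\right\rangle}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\numberwithin{equation}{section}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\thesection.\arabic{subsection}}

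\begin{document}

\title[Interacting Complex Fields]{\bf Interacting Complex Fields:\\
$P(\varphi)_2$ on Every Allowable Complex Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the $P(\varphi)_2$ quantum field theory, at arbitrary coupling, on every compact surface with a complex metric that is allowable in the sense of Kontsevich and Segal. The amplitudes are trace-class operators. They depend holomorphically on the metric, compose under gluing, and are reflection positive. Up to a scalar factor, they converge at a globally hyperbolic Lorentzian metric to the unitary time evolution of the interacting field.

For a complex metric the free field is in general not given by a measure on real fields. We show that it is given by a complex measure of finite variation on complex fields whose imaginary part obeys deterministic bounds. This restores $L_p$ estimates for complex classical fields.
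\end{abstract}

\maketitle

\tableofcontents

\section{Complex Metrics}

\subsection{Overview}
We study an interacting scalar field on a surface whose metric is complex. Following Kontsevich and Segal \cite{KS}, call a complex symmetric tensor $g$ on a surface \emph{allowable} if $\det g$ has a square root $w$ such that
\begin{equation}\label{allowable}
\re w>0\;,\qquad \re a>0\;,\qquad\text{where}\quad a=w\,g^{-1}\;.
\end{equation}
Note that $\det a=1$. Riemannian metrics are allowable, and Lorentzian metrics lie on the boundary of the allowable ones. The action of a real field $\phi$ is
\begin{equation}\label{action}
\tfrac12\,Q_g(\phi,\phi)+\int w\,P(\phi)\;,\qquad
Q_g(\phi,\psi)=\int a(d\phi,d\psi)+m^2w\,\phi\psi\;.
\end{equation}
Throughout, $m>0$, and $P$ is a real polynomial of degree $2r\geqslant4$ with positive leading coefficient.

We prove that the quantum theory with this action exists on the whole allowable domain. There is no restriction on the coefficients of $P$, on the topology of the surface, or on how far $g$ is from a Riemannian metric.

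\subsection{More Details}
Segal proposed to define a quantum field theory by the operators that it assigns to cobordisms \cite{Segal}. Kontsevich and Segal \cite{KS} added the requirement that these operators be holomorphic functions of an allowable complex metric. This is their formulation of the positivity of energy, and it gives Wick rotation a meaning on a spacetime with no symmetry. The condition \eqref{allowable} appears earlier in work of Louko and Sorkin \cite{LS}, and Witten has examined its role in gravity \cite{Witten}.

For \emph{Riemannian} metrics, Pickrell \cite{Pickrell} and Lin \cite{Lin} verified Segal's axioms for $P(\varphi)_2$, and Guillarmou, Kupiainen, Rhodes and Vargas did so for Liouville theory \cite{GKRV}. These constructions are probabilistic. For \emph{complex} metrics we know of no earlier example that is neither Gaussian nor conformal.

The obstacle is described by Jaffe, J\"akel and Martinez \cite{JJM}, whose paper is our starting point. They realize Gaussian fields with a complex covariance $D$ as commuting operators, and they characterize reflection positivity (RP) for such fields. They also point out that in their examples there is no underlying measure, so that the $L_p$ estimates of constructive field theory are lost. In a sequel \cite{JJM2} they treat the $P(\varphi)_2$ Hamiltonian plus a multiple of the momentum, and they recover the spectrum condition of Heifets and Osipov \cite{HO}. That example corresponds to a one-parameter family of constant complex metrics.

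Complex coupling constants with a real covariance are classical; see for instance \cite{EMS}. Complex kinetic terms have been handled for many-boson systems by decompositions into large and small fields \cite{BFKT}. In real time, Dimock studied $P(\varphi)_2$ models with variable coefficients \cite{Dimock}, and Torre and Varadarajan studied the free evolution between arbitrary Cauchy circles \cite{TV}.

\subsection{This Work}
Let $S^1=\mathbb R/2\pi\mathbb Z$ and $\omega=(1-\partial_y^2)^{1/2}$. Let $\mu$ be the real Gaussian measure with covariance $(2\omega)^{-1}$, and put $\mathcal H=L_2(\mu)$. We also write $\omega$ and $\mu$ for the corresponding objects on several circles.

A \emph{surface} $\X$ is smooth and compact, not necessarily connected, and has $b\geqslant0$ boundary circles, each parametrized by $S^1$. A metric is given on a slightly larger surface, so that every boundary circle carries a germ of a metric, as in \cite{KS}. These germs are arbitrary. A function of $g$ is \emph{holomorphic} if it is holomorphic along every smooth family of metrics that depends holomorphically on finitely many parameters.

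\begin{theorem}[\bf $P(\varphi)_2$ on Allowable Metrics]\label{main}
For every surface $\X$ and every allowable metric $g$ there is a vector $Z(\X,g)\in\mathcal H^{\otimes b}$ with the following properties.
\begin{enumerate}
\item[(i)] If $g$ is Riemannian, $Z(\X,g)$ is the $P(\varphi)_2$ functional integral with given boundary values, namely \eqref{amplitude} with the normalization \eqref{Zdef}.

\item[(ii)] $Z(\X,g)$ is holomorphic in $g$. It is invariant under diffeomorphisms that respect the parametrizations, and it takes disjoint unions to tensor products.

\item[(iii)] If $\X$ is cut into $\X_1$ and $\X_2$ along a union $\Sigma$ of parametrized interior circles, then
\[
Z(\X,g)=\int Z(\X_1,g)\,Z(\X_2,g)\,d\mu(\varphi_\Sigma)\;.
\]
For any division of the boundary into incoming and outgoing circles, $Z(\X,g)$ is the kernel of a trace-class operator. If the incoming and outgoing germs match, its trace is the value of $Z$ on the closed surface obtained by joining them.

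\item[(iv)] One has $Z(\X,\overline g)=\overline{Z(\X,g)}$. Suppose that a reflection $\vartheta$ of a closed surface $\X$ exchanges two halves $\X_\pm$, fixes their common boundary pointwise, and satisfies $\vartheta^*g=\overline g$. Then $Z(\X,g)=\|Z(\X_+,g)\|^2$.

\item[(v)] Let $\X=[0,1]\times S^1$ and $g_s=s^2\nu^2dt^2+\ell^2dy^2$, where $\nu$ and $\ell$ are smooth positive functions of $(t,y)$ and $\re s>0$. Then $Z(\X,g_s)=c(s)\,\mathcal U(s)$, where the scalar $c(s)$ is holomorphic, nowhere zero, and independent of $P$. As $s\to i$, the operators $\mathcal U(s)$ converge strongly to a unitary operator. It is the time evolution of the $P(\varphi)_2$ field in the Lorentzian metric $-\nu^2dt^2+\ell^2dy^2$.
\end{enumerate}
Properties (i) and (ii) determine $Z$.
\end{theorem}

Thus $Z$ is a holomorphic, reflection-positive functor on the two-dimensional cobordism category of \cite{KS}. Every Lorentzian cylinder foliated by spacelike circles, the two boundary circles among them, has the form in (v): one transports the coordinate $y$ along the normals to the leaves.

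Three limits on the statement should be noted. It concerns compact surfaces only. In \cite{KS} the state spaces are completed to inverse limits over nearby circles, whereas we state holomorphy in the fixed Hilbert space $\mathcal H$. Finally, we do not study the limit of the free-field factor $c(s)$.

In \S\ref{sec:measure} we construct a measure for a complex Gaussian field. In \S\ref{sec:interaction} we use it to remove the ultraviolet cutoff for every covariance that obeys the bounds of \cite{JJM}, and we show that the interaction preserves RP. In \S\ref{sec:closed} and \S\ref{sec:quantization} we prove (i)--(iv), and in \S\ref{sec:realtime} we prove (v).

\subsection{Where the Measure Lives}
Write $D=K+iL$. By a criterion of Yngvason \cite[Proposition I.2]{JJM}, a Gaussian measure on real fields with covariance $D$ exists only if $K^{-1/2}LK^{-1/2}$ is Hilbert--Schmidt. Cameron had found the same obstruction for Wiener measure with complex variance \cite{Cameron}. For a metric with non-real $a$, the total variation at momentum cutoff $\kappa$ grows like $e^{c\kappa^2}$, which is far too fast for Nelson's stability argument \cite{Nelson}.

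One can instead represent $D$ by a complex-valued Gaussian field $\Phi$ on a probability space, as in \cite{JJM}, or as Doss did for the Schr\"odinger equation \cite{Doss}. Then there is no oscillating density, but $\re\Phi^4$ is unbounded below.

We combine the two representations. We keep $\Phi$ when its imaginary part has typical size. Otherwise we remove the excess by shifting the contour of integration of an independent real Gaussian field. The shift produces a weight, and the Gaussian isoperimetric inequality shows that this weight is integrable, with a bound independent of the dimension. The imaginary part that remains at scale $\kappa$ is $O(\log\kappa)$, which Nelson's argument tolerates.

\section{Complex Gaussian Fields and Their Measures}\label{sec:measure}

Let $\mathfrak H$ be a real, separable Hilbert space of test functions. Let $K$ and $L$ be real symmetric forms on $\mathfrak H$, and extend $D=K+iL$ bilinearly to $\mathfrak H_{\mathbb C}$. As in \cite[\S II.3]{JJM}, assume that for positive constants $M_1,M_2,M_3$,
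\begin{equation}\label{Dbound}
M_1\|f\|^2\leqslant K(f,f)\leqslant M_2\|f\|^2\;,\qquad |L(f,f)|\leqslant M_3\,K(f,f)\;.
\end{equation}
For linearly independent $e_1,\dots,e_n\in\mathfrak H$, the matrix $\mathsf D=(D(e_j,e_k))$ and its inverse have positive real parts. So a function $F$ of the real variables $x_j=\phi(e_j)$, of at most exponential growth, has the expectation
\begin{equation}\label{cylinder}
\lra{F}_D=\det(2\pi\mathsf D)^{-1/2}\int_{\mathbb R^n}F(x)\,e^{-\frac12x\cdot\mathsf D^{-1}x}\,dx\;.
\end{equation}
These expectations are consistent, and $\lra{e^{i\phi(f)}}_D=e^{-\frac12D(f,f)}$ for $f\in\mathfrak H_{\mathbb C}$. By a \emph{tube} we mean a set $\{z\in\mathbb C^n:|\im z|\leqslant R\}$.

\begin{proposition}[\bf A Measure on Complex Fields]\label{measure}
Let $f_1,f_2,\ldots\in\mathfrak H$ be non-zero, and let $b_j>0$ satisfy
\begin{equation}\label{summable}
\sum_j\exp\Bigl(-\frac{b_j^2}{M_2M_3^2\,\|f_j\|^2}\Bigr)\leqslant\frac14\;.
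\end{equation}
There is a probability space carrying a real standard Gaussian process $\Xi$ on a Hilbert space, a random bounded linear functional $h$ on $\mathfrak H_{\mathbb C}$, and a complex weight $\rho$, and there is a complex-linear operator $\sigma$ with $\sigma^{\rm T}\sigma=D$ and $\|\sigma\|^2\leqslant M_2(1+M_3^2)$, such that the fields
\[
\Phi(f)=\Xi(\sigma f)\;,\qquad \widetilde\Phi=\Phi+h
\]
have the following properties.
\begin{enumerate}
\item[(i)] Almost surely, $|\im\widetilde\Phi(f_j)|\leqslant b_j$ for all $j$.
\item[(ii)] $\Prob\bigl(\|h\|>M_2^{1/2}M_3\,t\bigr)\leqslant e^{-t^2/2}$ for $t\geqslant0$.
\item[(iii)] With $\theta=M_3^2/(1+M_3^2)$, one has $\E|\rho|^p\leqslant(1-p\theta)^{-1}$ for $1\leqslant p<1/\theta$.
\item[(iv)] Let $F(\phi)=e^{i\phi(f)}\,G(\phi(f_1),\dots,\phi(f_n))$, where $f\in\mathfrak H_{\mathbb C}$ and $G$ is entire and bounded on every tube. Then
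\[
\lra{F}_D=\E\bigl[\rho\,F(\widetilde\Phi)\bigr]\;.
\]
\end{enumerate}
\end{proposition}

In particular, the countably additive measure $\rho\,d\Prob$ has total variation at most $1+M_3^2$.

\begin{proof}[\bf Proof]
In this proof we use $K$ as the inner product, written $(\,\cdot\,,\cdot\,)$, with norm $|\cdot|$. Then $L(f,f')=(f,\mathsf Lf')$ for a symmetric operator $\mathsf L$ of norm at most $M_3$. Put $S=(1+\mathsf L^2)^{1/2}$. Let $\Xi=(\xi,\xi')$ consist of two independent standard Gaussian processes on this Hilbert space, and define
\[
\Phi(f)=\tfrac1{\sqrt2}\,\xi\bigl((1+i\mathsf L)f\bigr)+\tfrac1{\sqrt2}\,\xi'(Sf)\;.
\]
Since $(1+i\mathsf L)^2+S^2=2(1+i\mathsf L)$, this defines an operator $\sigma$ as claimed.

{\bf The shift.} Let $u_n$ be the element of least norm in the closed convex set
\[
\bigl\{u\in\mathfrak H:\ |\xi(\mathsf Lf_j)-(u,\mathsf Lf_j)|\leqslant\sqrt2\,b_j\ \text{ for }j\leqslant n\bigr\}\;.
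\]
On the span of $\mathsf Lf_1,\dots,\mathsf Lf_n$, the process $\xi$ is a standard Gaussian vector. The vector $u_n$ is a continuous function of it, and $|u_n|$ is its distance from a fixed convex set. By \eqref{summable} and a union bound, that set has Gaussian measure at least $\frac12$. The isoperimetric inequality of Borell, Sudakov and Tsirelson \cite{Borell,ST} therefore gives $\Prob(|u_n|>t)\leqslant e^{-t^2/2}$.

The convex sets decrease with $n$, so $|u_{n'}-u_n|^2\leqslant|u_{n'}|^2-|u_n|^2$ for $n\leqslant n'$. Hence $|u_n|$ increases, and $u_n$ converges almost surely to a function $u$ of $\xi$ with
\begin{equation}\label{utail}
\Prob(|u|>t)\leqslant e^{-t^2/2}\;.
\end{equation}
Define
\[
v=S^{-1}\mathsf Lu\;,\qquad h(f)=-\tfrac{i}{\sqrt2}\,(v,Sf)\;,\qquad \rho=e^{\,i\xi'(v)+\frac12|v|^2}\;.
\]
Here $\xi'(v)$ is well defined, because $v$ is independent of $\xi'$. For real $f$,
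\[
\sqrt2\,\im\widetilde\Phi(f)=\xi(\mathsf Lf)-(u,\mathsf Lf)\;,
\]
which proves (i). Statement (ii) follows from \eqref{utail}. So does (iii), since $|v|^2\leqslant\theta|u|^2$ and $\frac12|u|^2$ is stochastically dominated by an exponential variable of mean one.

{\bf The representation.} For fixed $v\in\mathfrak H$ and $q\in\mathfrak H_{\mathbb C}$,
\[
\E\bigl[e^{\,i\xi'(v)+\frac12|v|^2}\,e^{\,i\xi'(q)+(v,q)}\bigr]=e^{-\frac12(q,q)}=\E\bigl[e^{\,i\xi'(q)}\bigr]\;.
\]
By (ii), (iii) and H\"older's inequality, $\rho\,e^{i\widetilde\Phi(f)}$ is integrable. Condition on $\xi$ and take $q=Sf/\sqrt2$. This gives
\[
\E\bigl[\rho\,e^{i\widetilde\Phi(f)}\bigr]=\E\bigl[e^{i\Phi(f)}\bigr]=e^{-\frac12D(f,f)}\;,
\]
which is (iv) for $G(z)=e^{ik\cdot z}$ with $k\in\mathbb R^n$.

For general $G$ put $G_\varepsilon(z)=G(z)e^{-\varepsilon z\cdot z}$. A shift of contour shows that the Fourier transform of $G_\varepsilon$ on $\mathbb R^n$ decays faster than any exponential. Hence $G_\varepsilon(z)=\int\widehat G_\varepsilon(k)e^{ik\cdot z}dk$, and this integral converges absolutely and uniformly on tubes. By (i) and Fubini's theorem, (iv) holds for $G_\varepsilon$. The functions $G_\varepsilon$ with $\varepsilon\leqslant1$ are uniformly bounded on each tube, so dominated convergence applies to both sides as $\varepsilon\to0$.
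\end{proof}

\section{Interacting Fields}\label{sec:interaction}

Let $\X$ be a closed surface with an auxiliary smooth Riemannian metric, area element $dx$, and Laplacian $\Delta$. Let $\mathfrak H=H^{-1}(\X)$, with the inner product given by the kernel $G_0(x,y)$ of $(1-\Delta)^{-1}$. Let $D$ satisfy \eqref{Dbound}. We assume neither translation invariance nor any regularity of the kernel of $D$. Constants $C,c>0$ may change from line to line.

\begin{definition}
A \emph{cutoff} assigns to each $\kappa\in\{2,4,8,\dots\}$ and $x\in\X$ a probability density $j_{\kappa,x}\leqslant C\kappa^2$ supported within distance $C/\kappa$ of $x$. The map $x\mapsto j_{\kappa,x}$ is measurable and takes at most $C\kappa^2$ values.
\end{definition}

For example, one can average over the cells of a regular subdivision. Put $\phi_\kappa(x)=\phi(j_{\kappa,x})$. For a polynomial $q$, with $\partial$ the derivative in its argument, define
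\[
\wick{q(\phi_\kappa(x))}_D=\bigl(e^{-\frac12D(j_{\kappa,x},\,j_{\kappa,x})\,\partial^2}q\bigr)(\phi_\kappa(x))\;.
\]
We consider the interactions
\begin{equation}\label{Vkappa}
V_\kappa(\phi)=\sum_{n=0}^{2r}\int_\X c_n(x)\,\wick{\phi_\kappa(x)^n}_D\,dx\;,
\end{equation}
with complex coefficients that satisfy
\begin{equation}\label{coefficients}
c_{2r}\in L_\infty\;,\qquad \re c_{2r}\geqslant\lambda>0\;,\qquad c_n\in L_{2r}\quad(n<2r)\;.
\end{equation}
The function $V_\kappa$ depends on finitely many variables. Thus $\lra{e^{i\phi(f)-V_\kappa}}_D$ is an ordinary integral \eqref{cylinder} over real fields.

\subsection{Removal of the Cutoff}

\begin{theorem}[\bf Stability for Complex Covariances]\label{stability}
Assume \eqref{Dbound} and \eqref{coefficients}. For every $f\in\mathfrak H_{\mathbb C}$, the limit
\[
\lra{e^{i\phi(f)-V}}_D=\lim_{\kappa\to\infty}\lra{e^{i\phi(f)-V_\kappa}}_D
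\]
exists and is independent of the cutoff. It is holomorphic in $D$ and in the $c_n$. It equals $\E[\rho\,e^{-W}e^{i\widetilde\Phi(f)}]$, where $\rho$ and $\widetilde\Phi$ are as in Proposition~\ref{measure}, and $e^{-W}\in L_q(\Prob)$ for all $q<\infty$.
\end{theorem}

\begin{proof}[\bf Proof]
The constants below depend on $D$ and the $c_n$ only through the $M_i$, $\lambda$, and the norms in \eqref{coefficients}.

{\bf The kernels.} Let $\kappa\leqslant\kappa'$ and $G_{\kappa\kappa'}(x,y)=\lra{j_{\kappa,x},j_{\kappa',y}}_{\mathfrak H}$. The kernel $G_0$ has a logarithmic singularity, and $|\nabla G_0|\leqslant C/\dist(x,y)$. Hence $|G_{\kappa\kappa'}|\leqslant C\log\kappa$ everywhere, and
\[
|G_{\kappa\kappa'}(x,y)-G_0(x,y)|\leqslant\frac{C}{\kappa\,\dist(x,y)}\qquad\text{for}\quad\dist(x,y)\geqslant C/\kappa\;.
\]
It follows that $\|G_{\kappa\kappa'}^n-G_0^n\|_{L_2(\X\times\X)}\leqslant C\kappa^{-1/2}$ for $n\leqslant 2r$. The tensors
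\[
k_{n,\kappa}=\int c_n(x)\,j_{\kappa,x}^{\otimes n}\,dx\in\mathfrak H_{\mathbb C}^{\otimes n}
\]
have the inner products $\iint\overline{c_n(x)}\,c_n(y)\,G_{\kappa\kappa'}(x,y)^n\,dx\,dy$. Therefore
\begin{equation}\label{kernels}
\|k_{n,\kappa}\|\leqslant C\|c_n\|_2\;,\qquad\|k_{n,\kappa}-k_{n,\kappa'}\|\leqslant C\kappa^{-1/4}\|c_n\|_2\;.
\end{equation}
This also holds if the two tensors come from different cutoffs.

{\bf The lower bound.} Apply Proposition~\ref{measure} to the countable family of all $j_{\kappa,x}$, with the bounds $A\log\kappa$. At scale $\kappa$ there are at most $C\kappa^2$ such functions, and $\|j_{\kappa,x}\|^2\leqslant C\log\kappa$. So \eqref{summable} holds if $A$ is large.

Let $\phi_\kappa(x)=\alpha+i\beta$ with $|\beta|\leqslant A\log\kappa$. Since $|D(j_{\kappa,x},j_{\kappa,x})|\leqslant C\log\kappa$, Young's inequality gives
\[
\re\sum_nc_n(x)\,\wick{\phi_\kappa(x)^n}_D\geqslant\frac\lambda2\,\alpha^{2r}-C(\log\kappa)^{2r}-C\sum_{n<2r}|c_n(x)|^{2r/(2r-n)}\;.
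\]
The last sum is integrable. As $A$ can be arbitrary in this inequality, $e^{-V_\kappa}$ is bounded on every tube. With $W_\kappa=V_\kappa(\widetilde\Phi)$ we obtain
\begin{equation}\label{lower}
\lra{e^{i\phi(f)-V_\kappa}}_D=\E\bigl[\rho\,e^{-W_\kappa}e^{i\widetilde\Phi(f)}\bigr]\;,\qquad\re W_\kappa\geqslant-C_1(\log\kappa)^{2r}\;.
\end{equation}

{\bf The differences.} Since $\sigma^{\rm T}\sigma=D$, the variable $\wick{\Phi_\kappa(x)^l}_D$ is the multiple Wiener integral of $(\sigma j_{\kappa,x})^{\otimes l}$ with respect to $\Xi$. The binomial formula for Wick powers gives
\begin{align*}
W_\kappa&=\sum_{l\leqslant n\leqslant2r}\binom nl\,h^{\otimes(n-l)}(T_{n,l,\kappa})\;,\\
T_{n,l,\kappa}&=\int c_n(x)\,\wick{\Phi_\kappa(x)^l}_D\;j_{\kappa,x}^{\otimes(n-l)}\,dx\;.
\end{align*}
The Hilbert-space-valued variable $T_{n,l,\kappa}$ lies in the $l^{\rm th}$ Wiener chaos. It arises from $k_{n,\kappa}$ by applying $\sigma$ and the Wiener integral to $l$ of the factors. By hypercontractivity and \eqref{kernels}, for $q\geqslant2$,
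\[
\|T_{n,l,\kappa}-T_{n,l,\kappa'}\|_{L_q}\leqslant Cq^{l/2}\kappa^{-1/4}\;.
\]
The $L_q$ norm of $\|h\|$ is at most $Cq^{1/2}$. H\"older's inequality, which requires no independence of $h$ and $\Xi$, yields
\begin{equation}\label{difference}
\|W_\kappa-W_{\kappa'}\|_{L_q}\leqslant Cq^{r}\kappa^{-1/4}\qquad\text{for}\quad\kappa\leqslant\kappa'\;.
\end{equation}
In particular $W_\kappa$ has a limit $W$ in every $L_q$.

{\bf Nelson's argument.} Use \eqref{lower}, \eqref{difference}, and Chebyshev's inequality with $q=c\kappa^{1/(4r)}$. For all $\kappa$ and $\kappa'$,
\[
\Prob\bigl(\re W_{\kappa'}<-C_1(\log\kappa)^{2r}-1\bigr)\leqslant C\exp\bigl(-c\kappa^{1/(4r)}\bigr)\;;
\]
for $\kappa>\kappa'$ the event is empty. Summing over $\kappa$ shows that $e^{-W_{\kappa'}}$ is bounded in every $L_q$, uniformly in $\kappa'$. With \eqref{difference} this gives
\[
\|e^{-W_\kappa}-e^{-W}\|_{L_q}\leqslant C_q\,\kappa^{-1/4}\;.
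\]
Since $\rho\,e^{i\widetilde\Phi(f)}\in L_p$ for some $p>1$, the expectations in \eqref{lower} converge to the stated limit.

The convergence is locally uniform in $D$ and the $c_n$. The integrals \eqref{cylinder} are holomorphic in these data, so the limit is holomorphic. To compare two cutoffs, apply Proposition~\ref{measure} to both families at once. By \eqref{kernels} they lead to the same $W$.
\end{proof}

\subsection{Reflection Positivity}
Let $\X$ be a flat torus $S^1\times S^1$, with time reflection $\vartheta$ and positive-time half $\X_+$. Take the $c_n$ to be the coefficients of $P$, and put $S(f)=\lra{e^{i\phi(f)-V}}_D$.

\begin{proposition}[\bf The Interaction Preserves RP]\label{RP}
Assume \eqref{Dbound}. Suppose that $\vartheta D\vartheta=\overline D$, and that $0\leqslant\vartheta D$ on $L_2(\X_+)$. Then the matrix $S(f_k-\vartheta f_j)$ is positive semidefinite for all real $f_1,\dots,f_N\in L_2(\X_+)$.
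\end{proposition}

\begin{proof}[\bf Proof]
For real fields put $(\Theta F)(\phi)=\overline{F(\vartheta\phi)}$. The Gaussian functional satisfies $\lra{(\Theta F)F}_D\geqslant0$ for trigonometric polynomials $F$ in positive-time fields; the proof of \cite[Proposition III.3]{JJM} applies on the torus. In finitely many variables, \eqref{cylinder} is a finite measure. So the inequality extends to bounded continuous functions of finitely many positive-time fields.

Define the cutoff by averages over a $\vartheta$-invariant grid whose lines include $\partial\X_+$. Then $V_\kappa=V_\kappa^++\Theta V_\kappa^+$, where $V_\kappa^+$ is the integral over $\X_+$. Take $F=e^{-V_\kappa^+}\sum_j\alpha_je^{i\phi(f_j)}$, and let $\kappa\to\infty$.
\end{proof}

\section{Closed Surfaces}\label{sec:closed}

In this section a metric may jump across finitely many disjoint circles, which we call \emph{seams}. It is smooth and allowable on the closure of each piece. Seams will be needed in \S\ref{sec:quantization}.

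\subsection{Allowable Metrics}

\begin{lemma}\label{strip}
For every allowable $g$ on a surface, there is a holomorphic family $g^z$ of allowable metrics on a strip $|\re z|<\varepsilon$ such that $g^i=g$, $g^{-i}=\overline g$, and $g^z$ is Riemannian for real $z$. In particular, a holomorphic function of $g$ that vanishes on Riemannian metrics vanishes identically.
\end{lemma}

\begin{proof}[\bf Proof]
Put $w^z=\re w+z\im w$ and $\beta^z=\re a+z\im a$. Both have positive real part if $\varepsilon$ is small. Let $a^z=\beta^z/\sqrt{\det\beta^z}$, with the branch that is positive on positive matrices. At each point, a real change of basis makes $\beta^z$ diagonal, with entries $\beta_1,\beta_2$ in the right half-plane. Then $a^z$ has the entries $(\beta_1/\beta_2)^{\pm1/2}$, which also lie in the right half-plane. The metrics $g^z=w^z(a^z)^{-1}$ have the stated properties.
\end{proof}

Let $\X$ be closed. The form $Q_g$ is bounded on $H^1(\X)$ and its real part is coercive. Its inverse $D_g$ is holomorphic in $g$. For real $f$ and $u=D_gf$, one has $\re D_g(f,f)=\re Q_g(\overline u,u)$. So $D_g$ satisfies \eqref{Dbound}, locally uniformly in $g$.

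\subsection{Local Wick Ordering}
Gluing requires a Wick ordering that depends only locally on the metric. For Riemannian $g$, one orders with respect to the kernel $-\frac1{2\pi}\log\dist_g(x,y)$, as in \cite{Pickrell}. On a compact set $\Lambda$ away from seams and boundary, this means taking the limit in probability
\begin{equation}\label{local}
V_{g,\Lambda}(\phi)=\lim_{\kappa\to\infty}\int_\Lambda w\,\bigl(e^{-\frac12\tau_\kappa(x)\partial^2}P\bigr)(\phi_\kappa(x))\;,
\end{equation}
where $\tau_\kappa(x)$ is the average of that kernel against $j_{\kappa,x}\otimes j_{\kappa,x}$. The function $D_g(x,y)+\frac1{2\pi}\log\dist_g(x,y)$ is continuous near the diagonal of $\Lambda$. Call its diagonal value $R_g(x)$. Then \eqref{local} is the contribution of $\Lambda$ to
\begin{equation}\label{Vg}
V_g=\int_\X w\;\wick{\bigl(e^{\frac12R_g(x)\partial^2}P\bigr)(\phi(x))}_{D_g}\;.
\end{equation}

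\begin{lemma}\label{regularpart}
For $x$ off the seams, $R_g(x)$ extends holomorphically to allowable metrics. Locally uniformly in $g$,
\[
|R_g(x)|\leqslant C\bigl(1+|\log\delta(x)|\bigr)\;,
\]
where $\delta(x)$ is a small fixed multiple of $\min\{1,\dist(x,\text{\rm seams})\}$.
\end{lemma}

\begin{proof}[\bf Proof]
Work in one of finitely many charts, and write $\delta=\delta(x)$. Let $\eta$ be a smooth function supported in the unit disc and equal to $1$ near the origin. For a real vector $e\neq0$, the number $g_x(e,e)=w(x)\,a(x)^{-1}(e,e)$ is a product of two numbers with positive real part. So its principal logarithm is defined. Put
\[
E_x(y)=-\frac1{4\pi}\,\eta\Bigl(\frac{y-x}\delta\Bigr)\log\frac{g_x(y-x,y-x)}{\delta^2}\;.
\]
For $y\neq x$ let $e_x=(-\dv a\nabla+m^2w)E_x$. The operator with the frozen coefficient $a(x)$ annihilates the logarithm. Hence $e_x$ is supported in the disc of radius $\delta$, and $|e_x(y)|\leqslant C/(\delta|y-x|)$. It follows that $|\int E_xe_x|\leqslant C$ and $\|e_x\|_{H^{-1}}^2\leqslant C(1+|\log\delta|)$.

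For Riemannian $g$, the distribution $(-\dv a\nabla+m^2w)E_x$ is $e_x$ plus the unit mass at $x$. Thus $D_g(x,\cdot)=E_x-D_ge_x$. Pairing this with $e_x$ gives the value of $D_ge_x$ at $x$, and so
\[
R_g(x)=\frac1{2\pi}\log\delta-\int E_xe_x+D_g(e_x,e_x)\;.
\]
The right side is holomorphic on allowable metrics and obeys the stated bound.
\end{proof}

The extension is unique by Lemma~\ref{strip}. The coefficients in \eqref{Vg} now satisfy \eqref{coefficients}. The leading one is a positive multiple of $w$, and the others are bounded by powers of $1+|\log\delta(x)|$. They are holomorphic in $g$ in the norms of \eqref{coefficients}. Theorem~\ref{stability} gives the following.

\begin{proposition}[\bf Closed Surfaces]\label{closed}
On a closed surface with seams, $\lra{e^{-V_g}}_{D_g}$ exists for every allowable metric and is holomorphic in the metrics of all the pieces.
\end{proposition}

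\subsection{The Determinant}\label{sec:det}
Now let $g$ be smooth, and allow $\X$ to have a boundary. Let $A_g=-w^{-1}\dv a\nabla+m^2$, with Dirichlet conditions. For $t\geqslant0$ the form of $w(A_g+t)$ has coercive real part. So $A_g+t$ is invertible, and the Dirichlet problem is elliptic with the parameter $t\geqslant0$. Seeley's resolvent expansion \cite{Seeley} then gives
\[
\Tr(A_g+t)^{-2}=\beta_0t^{-1}+\beta_1t^{-3/2}+\beta_2t^{-2}+O(t^{-2-c})\qquad\text{as}\quad t\to\infty\;,
\]
uniformly on compact families of metrics. The left side is holomorphic in $g$, hence so are the $\beta_j$ and the remainder. For $1<\re z<2$ the zeta function is
\[
\zeta_g(z)=\frac{\sin\pi z}{\pi(1-z)}\int_0^\infty t^{1-z}\,\Tr(A_g+t)^{-2}\,dt\;.
\]
Subtracting the three terms for $t\geqslant1$ continues it to $z=0$. This shows that $\log\det A_g=-\zeta_g'(0)$ is holomorphic in $g$.

\section{Quantization}\label{sec:quantization}

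\subsection{The Boundary Form}
Let $g$ be smooth and allowable on $\X$. For $\varphi\in H^{1/2}(\partial\X)$, let $\mathcal P_g\varphi$ be the solution of $A_gu=0$ with boundary value $\varphi$. The Dirichlet-to-Neumann form is
\[
N_g(\varphi,\psi)=Q_g(\mathcal P_g\varphi,\mathcal P_g\psi)\;.
\]
One of the two extensions here may be replaced by any other extension in $H^1$. For real $\varphi$ this gives $N_g(\varphi,\varphi)=Q_g(\mathcal P_g\varphi,\overline{\mathcal P_g\varphi})$, so $\re N_g$ is coercive. We regard $\omega$ as the form $\int\varphi\,\omega\psi\,dy$.

The next lemma is special to two dimensions. It is the reason why one Hilbert space serves for all germs.

\begin{lemma}\label{DN}
The form $N_g-\omega$ is of trace class on $H^{1/2}(\partial\X)$. It is holomorphic in $g$ in the trace norm.
\end{lemma}

\begin{proof}[\bf Proof]
Near a boundary circle take coordinates $(t,y)$, where $t\geqslant0$ and $y$ restricts to the given parameter. The numbers $b_\pm=(\pm i-a^{01})/a^{00}$ are the roots of $a^{00}b^2+2a^{01}b+a^{11}$. They are never real, since $\re a>0$. Deforming $g$ to a Riemannian metric by Lemma~\ref{strip} shows that $\pm\im b_\pm>0$.

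Choose polynomials $z_\pm$ of degree two in $t$ with $z_\pm(0,y)=y$ and $\partial_tz_\pm=b_\pm\partial_yz_\pm+O(t^2)$. Since $\det a=1$,
\[
a\nabla z_\pm=\pm i\,(\partial_yz_\pm,-\partial_tz_\pm)+O(t^2)\;.
\]
For $\pm n\geqslant0$ put $u_n=\eta(t)e^{inz_\pm}$, where $\eta$ has small support and equals $1$ near $t=0$. Then $|u_n|\leqslant Ce^{-c|n|t}$. The boundary value of $u_n$ is $e^{iny}$, and its outward conormal derivative is $|n|e^{iny}$.

A vector field $(\partial_yu,-\partial_tu)$ has no divergence. So $\epsilon_n=wA_gu_n$ is bounded by $C(1+n^2t^2)e^{-c|n|t}$. Also $\mathcal P_ge^{iny}=u_n-(wA_g)^{-1}\epsilon_n$. Therefore
\[
\|\epsilon_n\|_2^2+\|\mathcal P_ge^{iny}\|_2^2\leqslant C(1+|n|)^{-1}\;.
\]
The squared $H^{1/2}$ norm of $e^{iny}$ is of order $1+|n|$. Hence both $\mathcal P_g$ and the map $e^{iny}\mapsto\epsilon_n$ are Hilbert--Schmidt from $H^{1/2}$ to $L_2(\X)$. Green's formula gives
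\[
N_g(e^{iny},\psi)=Q_g(u_n,\mathcal P_g\psi)=|n|\int e^{iny}\psi\,dy+\int_\X\epsilon_n\,\mathcal P_g\psi\;.
\]
The last form is of trace class, and so is $\omega-|\partial_y|$. The bounds are locally uniform in $g$ and the matrix elements are holomorphic. This proves the second statement.
\end{proof}

Consider the symmetric forms $N$ with coercive real part for which $N-2\omega$ is of trace class. They make up a convex set, on which the Fredholm determinant
\[
\mathsf d(N)=\det\bigl((2\omega)^{-1}N\bigr)
\]
does not vanish. We define its powers by the holomorphic logarithm that is real on real forms.

\subsection{Riemannian Amplitudes}
The construction in this subsection is that of \cite{Pickrell,Lin}. We give the argument because we need it for metrics that do not match along the boundary.

Let $g$ be Riemannian, and let $\phi_0$ be the free field on $\X$ with Dirichlet conditions. For $\mu$-almost every $\varphi$ define
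\begin{equation}\label{amplitude}
\Psi(\X,g)(\varphi)=e^{-\frac12(N_g-\omega)(\varphi,\varphi)}\;\E\bigl[e^{-V_g(\phi_0+\mathcal P_g\varphi)}\bigr]\;.
\end{equation}
The quadratic form is defined almost everywhere by Lemma~\ref{DN}. The interaction $V_g$ is the limit in probability of \eqref{local} as $\Lambda$ exhausts the interior of $\X$.

To see that this limit exists, form the double of $\X$, with a seam along $\partial\X$. The free field of the double restricts on $\X$ to $\phi_0+\mathcal P_g\varphi$, where $\varphi$ is independent of $\phi_0$ and has covariance $(2N_g)^{-1}$. By Lemma~\ref{DN}, the law of $\varphi$ is equivalent to $\mu$. On the double the limit exists in $L_2$, by \eqref{kernels} and Lemma~\ref{regularpart}. The same estimates show that $V_g$ is additive when $\X$ is cut into pieces.

\begin{lemma}\label{Markov}
Let $\X$ be obtained by joining Riemannian surfaces $(\X_1,g_1)$ and $(\X_2,g_2)$ along circles $\Sigma$. Suppose that the resulting metric $g$ is smooth, or else that $\X$ is closed. Let $N_\Sigma$ be the restriction of $N_{g_1}+N_{g_2}$ to boundary values supported on $\Sigma$. Then
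\[
\int\Psi(\X_1,g_1)\,\Psi(\X_2,g_2)\,d\mu(\varphi_\Sigma)=\mathsf d(N_\Sigma)^{-1/2}\,\Psi(\X,g)\;,
\]
where $\Psi(\X,g)=\lra{e^{-V_g}}_{D_g}$ if $\X$ is closed.
\end{lemma}

\begin{proof}[\bf Proof]
Fix the field $\psi$ on $\partial\X$. The product of $d\mu(\varphi_\Sigma)$ with the two Gaussian factors in \eqref{amplitude} is a multiple of a Gaussian measure with covariance $N_\Sigma^{-1}$. Its mean is the restriction of $\mathcal P_g\psi$ to $\Sigma$. The form $N_g$ is the minimum of $N_{g_1}+N_{g_2}$ over $\varphi_\Sigma$. So completing the square gives the total mass
\[
\mathsf d(N_\Sigma)^{-1/2}\,e^{-\frac12(N_g-\omega)(\psi,\psi)}\;.
\]

The space $H_0^1(\X)$ is the $Q_g$-orthogonal sum of $H_0^1(\X_1)$, $H_0^1(\X_2)$, and the harmonic extensions of functions on $\Sigma$. Hence the normalized Gaussian measure above is the law on $\Sigma$ of the free field on $\X$ with boundary value $\psi$. Given $\varphi_\Sigma$, this field consists of independent free fields on $\X_1$ and $\X_2$ with the given boundary values. As $V_g=V_{g_1}+V_{g_2}$, the formula follows.
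\end{proof}

\subsection{Continuation of the Amplitudes}
We now use positivity to pass from scalar functions to vectors. Glaser used this device to continue Schwinger functions \cite{Glaser}. Write $(F,F')=\int FF'\,d\mu$ for the bilinear pairing on $\mathcal H^{\otimes b}$.

\begin{proposition}\label{continuation}
The vector $\Psi(g)=\Psi(\X,g)$ belongs to $\mathcal H^{\otimes b}$ and extends holomorphically to all allowable metrics. It satisfies $\Psi(\overline g)=\overline{\Psi(g)}$.
\end{proposition}

\begin{proof}[\bf Proof]
Let $g\cup g'$ be the metric on the double of $\X$ that equals $g$ on one half and $g'$ on the other. Put
\[
k(g,g')=\mathsf d(N_g+N_{g'})^{-1/2}\,\lra{e^{-V_{g\cup g'}}}_{D_{g\cup g'}}\;.
\]
By Proposition~\ref{closed} and Lemma~\ref{DN}, $k$ is holomorphic on pairs of allowable metrics. By Lemma~\ref{Markov},
\begin{equation}\label{Gram}
\bigl(\Psi(g),\Psi(g')\bigr)=k(g,g')
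\end{equation}
for Riemannian $g,g'$. In particular the real functions $\Psi(g)$ are square integrable. Let $\mathcal H_0$ be their closed complex span.

Fix an allowable $g$ and take the family $g^z$ of Lemma~\ref{strip}. The coordinate $\zeta=\tan(\pi z/(4\varepsilon))$ maps the strip onto the unit disc and commutes with conjugation. On the bidisc,
\[
k(g^z,g^{z'})=\sum_{j,l\geqslant0}k_{jl}\,\zeta^j\,\zeta'^{\,l}\;.
\]
For real $\zeta,\zeta'$ this kernel is real and positive semidefinite. Derivatives at the origin are limits of finite differences, so the matrix $(k_{jl})$ is also real and positive semidefinite. It is therefore the Gram matrix of real vectors $e_j$ in some Hilbert space.

Cauchy's estimates give $\|e_j\|^2=k_{jj}\leqslant C_RR^{-2j}$ for every $R<1$. Thus $e(\zeta)=\sum_j\zeta^je_j$ is holomorphic on the disc. Its values lie in the closed span of its values at real $\zeta$. By \eqref{Gram}, the assignment $e(\zeta)\mapsto\Psi(g^z)$ for real $\zeta$ extends to an isometry of that span into $\mathcal H_0$. This continues $z\mapsto\Psi(g^z)$ to the whole strip. Define $\Psi(g)$ as the value at $z=i$.

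The value at $z=-i$ is both $\Psi(\overline g)$ and $\overline{\Psi(g)}$. By continuation in $z$ and $z'$, \eqref{Gram} holds for all allowable $g,g'$. Hence $\|\Psi(g)\|^2=k(\overline g,g)$ is locally bounded along every holomorphic family. Moreover, the pairings of $\Psi(g)$ with a total subset of $\mathcal H_0$ are holomorphic. So $\Psi$ is holomorphic.
\end{proof}

\subsection{Gluing}
We use the gluing theorem for determinants of Burghelea, Friedlander and Kappeler \cite{BFK} in the following form. If a smooth Riemannian surface is cut along $\Sigma$ into $\X_1$ and $\X_2$, then
\begin{equation}\label{BFK}
\det A_g=\det A_{g_1}\,\det A_{g_2}\;\mathsf d(N_\Sigma)\prod_{\Gamma\subset\Sigma}\alpha_\Gamma(g)\;.
\end{equation}
Here $\alpha_\Gamma(g)>0$ depends only on the germ of $g$ along the parametrized circle $\Gamma$.

The theorem in \cite{BFK} is stated with the zeta determinant of $N_\Sigma$. By Lemma~\ref{DN} this is $\mathsf d(N_\Sigma)$ times the zeta determinant of $2\omega$ \cite{KV}, and we absorb the latter in $\alpha$. It is also stated for closed surfaces. If $\X$ has a boundary, embed it in a closed surface, and divide the formula for the cut $\Sigma\cup\partial\X$ by the formula for the cut $\partial\X$.

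For an allowable germ, define $\log\alpha_\Gamma(g)$ by \eqref{BFK}, applied to a thin annulus cut along $\Gamma$. By \S\ref{sec:det} and Lemma~\ref{DN} this is holomorphic. By Lemma~\ref{strip} it does not depend on the annulus. Finally, put
\begin{equation}\label{Zdef}
Z(\X,g)=(\det A_g)^{-1/2}\,\Psi(\X,g)\prod_{\Gamma\subset\partial\X}\alpha_\Gamma(g)^{-1/4}\;.
\end{equation}

\begin{proof}[\bf Proof of Theorem~\ref{main}, (i)--(iv)]
Statement (i) holds by definition. Holomorphy follows from Propositions~\ref{closed} and \ref{continuation}, and uniqueness from Lemma~\ref{strip}.

For Riemannian metrics, diffeomorphism invariance and the rule for disjoint unions are clear from \eqref{local} and \eqref{amplitude}. The gluing formula follows from Lemma~\ref{Markov} and \eqref{BFK}. Integration over $\varphi_\Sigma$ is a bounded bilinear map of the two vectors. So each of these identities is an equality of holomorphic functions of $g$, and by Lemma~\ref{strip} it holds for all allowable metrics. The same reasoning gives $Z(\X,\overline g)=\overline{Z(\X,g)}$. With the gluing formula, this proves (iv).

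A square-integrable kernel defines a Hilbert--Schmidt operator. If the incoming boundary is empty, the operator $Z(\X,g)$ has rank at most one. Otherwise, cut off a collar of the incoming boundary. This writes $Z(\X,g)$ as a product of two Hilbert--Schmidt operators, so it is of trace class. Its trace is the integral of the product of the two kernels over all their variables. By the gluing formula, that is the value of $Z$ on the closed surface.
\end{proof}

\begin{remark}
The parametrizations are only a convenience. Since $N_g$ is intrinsic, Lemma~\ref{DN} shows that the measure class of $\mu$ does not depend on them. For Riemannian $g$, a change of parametrization multiplies the half-density $Z\,(d\mu)^{1/2}$ by a positive number determined by the germ and the two parametrizations. The gluing formula forces the square of this number to be $1$. By Lemma~\ref{strip}, the half-density is intrinsic for all allowable $g$.
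\end{remark}

\section{Real Time}\label{sec:realtime}

Here we prove Theorem~\ref{main}(v). Put $\gamma=\nu/\ell$. The metric $g_s$ has $w=s\nu\ell$ and $a=\operatorname{diag}((s\gamma)^{-1},s\gamma)$, so it is allowable for $\re s>0$.

\subsection{The Hamiltonians}
For each $t$, define on $L_2(S^1)$ the operator
\[
B_t=\partial_y^*\,\gamma\,\partial_y-\omega\,\gamma\,\omega+m^2\nu\ell\;.
\]
Its first two terms have the Fourier matrix $\widehat\gamma(k-k')(kk'-\omega_k\omega_{k'})$, and
\[
0\leqslant\omega_k\omega_{k'}-kk'\leqslant1+\tfrac12(k-k')^2\;.
\]
So $B_t$ is bounded, and it is smooth in $t$. With Wick ordering relative to $\mu$, put
\[
U_t(\varphi)=\tfrac12\,\wick{(\varphi,B_t\varphi)}+\int\nu\ell\;\wick{\bigl(e^{\frac12R_t(y)\partial^2}P\bigr)(\varphi(y))}\;dy\;.
\]
Here $R_t(y)$ is the diagonal value of $(2\omega)^{-1}(y,y')+\frac1{2\pi}\log(\ell\,|y-y'|)$. Let $\nabla$ be the gradient with respect to $\varphi$ in $L_2(S^1)$, and define
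\[
\mathfrak h_t(F)=\int\Bigl(\tfrac12\,\|\gamma^{1/2}\nabla F\|^2+U_t\,|F|^2\Bigr)\,d\mu\;.
\]
Up to an additive constant, this is the form of the canonical Hamiltonian
\[
H(t)=\int\Bigl(\tfrac\gamma2\bigl(\pi^2+(\partial_y\varphi)^2\bigr)+\nu\ell\,\bigl(\tfrac12m^2\varphi^2+P(\varphi)\bigr)\Bigr)\,dy
\]
of the Lorentzian metric, with local Wick ordering.

With a Fourier cutoff $\kappa$, the potential $U_t$ is bounded below by $-C(\log\kappa)^r$. Indeed, its quadratic term is at least $-C\|\varphi_\kappa\|_2^2-C\log\kappa$, and $2r\geqslant4$. The cutoff changes $U_t$ by $O(\kappa^{-c})$ in $L_2(\mu)$. Nelson's argument, as in Theorem~\ref{stability}, shows that $e^{-U_t}\in L_q(\mu)$ for all $q<\infty$, uniformly in $t$.

By the logarithmic Sobolev inequality \cite{Gross}, the negative part of $U_t$ is then form bounded by the gradient term, with relative bound zero. So $\mathfrak h_t$ is closed and uniformly bounded below. By truncation, the bounded functions with square-integrable gradient are a core for every $\mathfrak h_t$.

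For small $\varepsilon$, the forms $\mathfrak h_t\pm\varepsilon\,\partial_t\mathfrak h_t$ have the same structure, with a positive coefficient of the gradient and a positive leading coefficient in the potential. They too are uniformly bounded below. Thus
\begin{equation}\label{hdot}
|\partial_t\mathfrak h_t(F)|\leqslant C\bigl(\mathfrak h_t(F)+C\|F\|^2\bigr)\;.
\end{equation}
By Gronwall's inequality, all the $\mathfrak h_t$ have the same form domain $\mathcal Q$.

\subsection{The Evolution}
We solve
\begin{equation}\label{evolution}
\dot\psi=-s\,H(t)\,\psi\;,\qquad\psi(0)=\psi_0\in\mathcal Q\;,
\end{equation}
for $\re s\geqslant0$, $s\neq0$. We use the energy method for forms with a constant domain; compare \cite{Kisynski}. Galerkin approximations in finite-dimensional subspaces of $\mathcal Q$ satisfy
\begin{equation}\label{energy}
\begin{aligned}
\frac d{dt}\|\psi\|^2&=-2\,(\re s)\,\mathfrak h_t(\psi)\;,\\
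\frac d{dt}\,\mathfrak h_t(\psi)&=(\partial_t\mathfrak h_t)(\psi)-2\,(\re s^{-1})\,\|\dot\psi\|^2\;.
\end{aligned}
\end{equation}
By \eqref{hdot} they are bounded in $L_\infty([0,1];\mathcal Q)$, locally uniformly in $s$. A weak limit solves \eqref{evolution}.

Every weak solution in $L_2([0,1];\mathcal Q)$ has its derivative in $L_2([0,1];\mathcal Q')$, and hence obeys the first identity in \eqref{energy}. So the solution $\psi^s$ is unique, and $\mathcal U(s)\psi_0=\psi^s(1)$ defines locally uniformly bounded operators on $\mathcal H$. They are holomorphic for $\re s>0$, because the Galerkin approximations are. The operator $\mathcal U(i)$ is isometric. It is unitary, since for $s=i$ one can also solve the equation backwards.

For two nearby values of $s$, the bound in $\mathcal Q$ gives
\[
\frac d{dt}\|\psi^s-\psi^{s'}\|^2\leqslant C\|\psi^s-\psi^{s'}\|^2+C|s-s'|\,\|\psi_0\|_{\mathcal Q}^2\;.
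\]
As $\mathcal Q$ is dense, $\mathcal U(s)\to\mathcal U(i)$ strongly when $s\to i$.

\subsection{Comparison with the Amplitude}
Let $s>0$. Let $\phi_t$ be the Ornstein--Uhlenbeck process with initial law $\mu$ and
\[
d\phi_t=-s\gamma\,\omega\phi_t\,dt+(s\gamma)^{1/2}\,d\mathcal W_t\;,
\]
where $\mathcal W$ is a cylindrical Brownian motion on $L_2(S^1)$. Its law is $\mu$ at every time, and its Dirichlet form at time $t$ is $s$ times the gradient term of $\mathfrak h_t$. For bounded $F$ and $\psi_0$ one has the Feynman--Kac formula
\begin{equation}\label{FK}
\bigl(F,\mathcal U(s)\psi_0\bigr)=\E\Bigl[F(\phi_{t=1})\,e^{-s\int_0^1U_t(\phi_t)\,dt}\,\psi_0(\phi_{t=0})\Bigr]\;.
\end{equation}
For bounded truncations of $U_t$, this follows from Duhamel's formula. When the truncation is removed, the solutions converge in every $L_q(\mu)$, by Jensen's inequality and dominated convergence. The first identity in \eqref{energy} and Fatou's lemma place the limit in $L_2([0,1];\mathcal Q)$. So the limit is the unique weak solution.

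The process is the Gaussian field on $\X$ whose inverse covariance is $Q_s^0+\omega$, where $\omega$ acts on the two boundary values and
\[
Q_s^0(\phi,\phi)=\iint\bigl((s\gamma)^{-1}(\partial_t\phi)^2+s\gamma\,(\omega\phi)^2\bigr)\,dy\,dt\;.
\]
On the other hand, the matrix elements of \eqref{amplitude} are integrals against the Gaussian measure with inverse covariance $Q_{g_s}+\omega$, multiplied by $\mathsf d(N_{g_s}+\omega)^{-1/2}$. The two inverse covariances differ by $s\int(\phi_t,B_t\phi_t)\,dt$. This form is bounded on $L_2(\X)$, so $T_s=s\,(Q_s^0+\omega)^{-1}B$ is Hilbert--Schmidt on $H^1(\X)$. The second Gaussian measure therefore has the density
\[
{\det}_2(1+T_s)^{1/2}\,\exp\Bigl(-\frac s2\int_0^1\wick{(\phi_t,B_t\phi_t)}\,dt\Bigr)
\]
with respect to the first, where $\det_2$ is the regularized Fredholm determinant.

The second term of $U_t$ is the locally ordered interaction \eqref{local}, with the field averaged along the circle only. Under the second Gaussian measure, its time integral equals $V_{g_s}$. Indeed, both reduce to the form \eqref{Vg}, because the continuous part of the covariance has the same diagonal value in every direction. Comparison with \eqref{FK} gives $Z(\X,g_s)=c(s)\,\mathcal U(s)$ for $s>0$, with
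\[
c(s)=\Bigl(\frac{{\det}_2(1+T_s)}{\det A_{g_s}\;\mathsf d(N_{g_s}+\omega)}\Bigr)^{1/2}\prod_{\Gamma\subset\partial\X}\alpha_\Gamma(g_s)^{-1/4}\;.
\]

For $\re s>0$, both $Q_s^0+\omega$ and $Q_{g_s}+\omega$ have coercive real parts, so $1+T_s$ is invertible. Hence $c(s)$ extends to a holomorphic function without zeros on this half-plane, and it does not involve $P$. The identity extends by holomorphy. This completes the proof of Theorem~\ref{main}.\qed

\begin{remark}\label{flat}
The constant metric $g=\tau^2dt^2+(dy+\beta\,dt)^2$ on $[0,1]\times S^1$ is allowable in the forward tube $|\im\beta|<\re\tau$. For real $\tau$ and $\beta$, its amplitude is $e^{-\tau H+i\beta\mathsf P}$. Here $H$ is the $P(\varphi)_2$ Hamiltonian on the circle, with a suitable additive constant, and $\mathsf P$ generates rotations. Applying the amplitude to joint eigenvectors extends this formula to the tube. The choice $\beta=iv\tau$, with $\tau>0$ and $-1<v<1$, gives the heat kernel of $H+v\mathsf P$, which is the example of \cite{JJM,JJM2}.
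\end{remark}

\section{Summary of Positivity Conditions and Their Consequences}

\subsection{Covariances}
\paragraph{\em Positive Real Part:}
The bounds \eqref{Dbound} give a measure on complex fields with total variation at most $1+M_3^2$ (Proposition~\ref{measure}). On a closed surface they suffice to remove the ultraviolet cutoff from every interaction that satisfies \eqref{coefficients} (Theorem~\ref{stability}).

\paragraph{\em Reflection Positivity:}
On a torus, the Gaussian conditions $\vartheta D\vartheta=\overline D$ and $0\leqslant\vartheta D$ on $L_2(\X_+)$ imply RP for the interacting field (Proposition~\ref{RP}).

\subsection{Metrics}
\paragraph{\em Allowability:}
The conditions $\re w>0$ and $\re a>0$ give trace-class amplitudes that are holomorphic in $g$ and compose under gluing (Theorem~\ref{main}(i)--(iii)).

\paragraph{\em Reflection Symmetry:}
If $\vartheta^*g=\overline g$, the partition function is the squared norm of the amplitude of one half of the surface (Theorem~\ref{main}(iv)).

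\paragraph{\em Spacelike Slices:}
On a Lorentzian cylinder foliated by spacelike circles, the normalized amplitudes have a unitary boundary value (Theorem~\ref{main}(v)).

\end{document}
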